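\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\pd}{\partial}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title[White noise without integrability]{On the invariance of white noise on the real line for quadratic Schr\"odinger systems and the Kawahara equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 35Q53, 35R60}

\begin{abstract}
The Cauchy problem with white noise on the whole real line as datum is solved for two dispersive models, without any use of integrability. The first is a class of Schr\"odinger systems with quadratic, possibly resonant, interaction, which includes second harmonic generation. The second is the Kawahara equation. The periodic Galerkin approximations are shown to converge in probability, at a polynomial rate, as the period and the frequency cutoff tend to infinity independently. The limit is a group of transformations preserving white noise, and its orbits solve the equation. For KdV such dynamics were constructed by Killip, Murphy, and Visan by means of the Lax operator. Here the mass is the only conserved quantity needed. The proof uses a non-decaying version of Fourier-Lebesgue norms, in which resonant interactions are bounded uniformly in the frequency, and normal forms that avoid squaring the noise.
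\end{abstract}

\keywords{white noise -- invariant measures in infinite volume -- quadratic Schr\"odinger systems -- Kawahara equation -- Fourier-Lebesgue norms}

\maketitle

\tableofcontents

\section{Introduction: Two models, one measure}

A Hamiltonian equation that conserves the $L^2$-norm should leave white noise invariant. We ask whether this can be proved on the real line when complete integrability is not available. This section introduces the equations and the norms.

The first model is the system
\begin{equation}\label{NLS}
i\pd_tu_a+d_a\pd_x^2u_a+e_au_a=\frac{\pd V}{\pd \overline{u}_a}(u),\qquad
V(u)=\operatorname{Re}\sum_{a,b,c} h_{abc}\,u_au_b\overline{u}_c,
\end{equation}
for finitely many complex valued functions $u_a$, with real $d_a$, $e_a$. We assume that there are numbers $\nu_a>0$ such that, whenever $h_{abc}\neq0$,
\begin{equation}\label{gauge}
\nu_a+\nu_b=\nu_c
\end{equation}
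and
\begin{equation}\label{nondeg}
d_a+d_b\neq0,\qquad d_a\neq d_c,\qquad d_b\neq d_c .
\end{equation}
By \eqref{gauge} the mass $\mathcal M=\sum_a\nu_a\int|u_a|^2dx$ is conserved. The best known example describes second harmonic generation in optics \cite{BDST}, \cite{HOT}:
\begin{equation}\label{SHG}
i\pd_tu_1+d_1\pd_x^2u_1=\overline{u}_1u_2,\qquad i\pd_tu_2+d_2\pd_x^2u_2+e_2u_2=\tfrac12u_1^2 .
\end{equation}
Here \eqref{nondeg} means $d_1\neq0$ and $d_2\neq d_1$. The second model is the Kawahara equation \cite{Kaw}
\begin{equation}\label{Kaw}
\pd_tu+\pd_x^5u+\beta\pd_x^3u=\pd_x(u^2),\qquad\beta\in\R,
\end{equation}
for real valued $u$, with mass $\mathcal M=\int u^2dx$. Neither \eqref{SHG} nor \eqref{Kaw} is believed to be integrable.

In both cases \emph{white noise} is the Gaussian measure $\mu$ with formal density $\exp(-\mathcal M/\vartheta)$, where $\vartheta>0$ is arbitrary and fixed. For \eqref{NLS} the components are thus independent complex white noises of intensities $\vartheta/\nu_a$. A typical sample has no decay, its local Sobolev regularity is below $-\frac12$, and its square is undefined.

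We write both models as
\begin{equation}\label{eq}
\LL u=Q(u,u),\qquad \LL=\pd_t+i\omega(D),
\end{equation}
with $Q$ bilinear and symmetric. For \eqref{Kaw} we have $\omega(\xi)=\xi^5-\beta\xi^3$. For \eqref{NLS} the unknown is the vector $(u,\overline u)$, and $\omega$ is diagonal with entries $\pm(d_a\xi^2-e_a)$. Each product occurring in $Q$ has a resonance function
$$\Omega(\xi_1,\xi_2)=\omega(\xi_1+\xi_2)-\omega(\xi_1)-\omega(\xi_2),$$
formed with the entries of $\omega$ that belong to the output and the two factors. For \eqref{NLS} this is a quadratic form $\Omega_0$ plus a constant. Condition \eqref{nondeg} says that $\Omega_0$ vanishes on none of the lines $\xi_1=0$, $\xi_2=0$, $\xi_1+\xi_2=0$. It may vanish on other lines. In the second equation of \eqref{SHG}, for instance,
$$\Omega_0=(d_2-\tfrac{d_1}2)(\xi_1+\xi_2)^2-\tfrac{d_1}2(\xi_1-\xi_2)^2,$$
so there are resonances at arbitrarily high frequencies as soon as $d_2/d_1\ge\frac12$.

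To handle them we borrow the main idea of Gr\"unrock's work \cite{G} on the mKdV and KdV hierarchies. There the Sobolev scale is replaced by the spaces with norm $\|f\|_{\widehat{L^r}}=\|\widehat f\|_{L^{r'}}$ and their weighted versions. For $r$ near $1$ such a norm prevents $\widehat f$ from concentrating on short intervals. An interaction can then be decomposed dyadically by the distance to the set where the phase degenerates, and each piece is estimated through the length of the frequency interval it occupies, see \cite[Sections 3.2 and 6]{G}.

White noise belongs to no $\widehat{L^r}$, but it shares this property. Fix an even $\psi\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\psi(\xi-n)=1$, and set for dyadic $N\ge1$
\begin{equation}\label{block}
|f|_N=\sup_{n\in\Z}\|\psi(D/N-n)f\|_{L^\infty}.
\end{equation}
H\"older's inequality gives $|f|_N\ls N^{1/r}\|f\|_{\widehat{L^r}}$, and $|f|_1$ is a uniformly local version of the endpoint norm $\|\widehat f\|_{L^\infty}$.\footnote{It is the norm of the modulation space $M^{\infty,\infty}$. The use of such spaces for Gaussian processes is discussed in \cite{BO}.} On bounded regions of phase space white noise satisfies $|f|_N\ls N^{1/2}$ up to a logarithm. A Besov norm would bound its part in a unit interval at frequency $\xi$ only by $|\xi|^{1/2}$, which is useless on a resonant line.

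\section{Statement of results}

\subsection{Concerning the Schr\"odinger systems}

Let $\chi$ be an even cutoff with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We take it in the Gevrey class of order $\frac32$, so that its Fourier transform and each derivative of the latter are $O(e^{-c|x|^{2/3}})$. Put $P_K=\chi(D/K)$. Let $u_0$ have the law $\mu$, and let $u_0^L$ be the periodic extension of its restriction to $[-\frac L2,\frac L2)$. For dyadic $L,K\ge2$ we denote by $u^{L,K}$ the solution of the finite dimensional problem
\begin{equation}\label{trunc}
\LL w=P_K^2Q(w,w),\qquad w(0)=P_Ku_0^L .
\end{equation}
With $J=(1-\pd_x^2)^{1/2}$, convergence will be measured in the Hilbert space $\XX$ with norm
$$\|f\|_{\XX}=\|\lb x\rb^{-1}J^{-6}f\|_{L^2(\R)},$$
which carries $\mu$.

\begin{theorem}\label{main1}
Consider \eqref{NLS} under the assumptions \eqref{gauge} and \eqref{nondeg}. There is a process $u(t)=\Phi_t(u_0)$, almost surely in $C(\R,\XX)$ and with $u(0)=u_0$, which has the following properties.
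\begin{itemize}
\item[a)] There is $\gamma>0$ such that for every $T>0$ and all dyadic $L,K$, with $\Lambda=\min(L,K)$,
$$\PP\Big(\sup_{|t|\le T}\|u^{L,K}(t)-u(t)\|_{\XX}>C_T\Lambda^{-\gamma}\Big)\le C_T\Lambda^{-\gamma}.$$
\item[b)] Each $\Phi_t$ preserves $\mu$, and for all $s,t\in\R$ we have $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost surely.
\item[c)] Almost surely $u$ solves \eqref{eq} in the sense that $Q(P_Nu,P_Nu)\to\LL u$ in $\mathcal D'(\R^2)$, as $N\to\infty$ through dyadic values.
\end{itemize}
\end{theorem}

The proof also shows that for fixed $L$ the limit $K\to\infty$ exists. By a), these periodic flows converge to $\Phi$ as $L\to\infty$. No renormalization is needed. The theorem covers the Galilean invariant case $d_2=d_1/2$ of \eqref{SHG}, where the resonant interaction is equally strong at all frequencies.

The closest earlier results are the following.
\begin{itemize}
\item On the circle, white noise is invariant for KdV. This was proved by Quastel and Valk\'o \cite{QV}, using the $H^{-1}$-theory of Kappeler and Topalov \cite{KT}, and by Oh \cite{Oh}, who works in spaces of Fourier-Lebesgue type.
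\item On the line, Killip, Murphy, and Visan \cite{KMV} constructed a KdV flow preserving white noise. Their method rests on commuting flows and the Green's function of the Lax operator. In their introduction they describe a direct passage from the circle to the line as out of reach, because the transport of norm is not controlled and the noise cannot be squared. Further invariant measures for KdV and mKdV on the line were obtained by Forlano, Killip, and Visan \cite{FKV}, again through integrability.
\item Without integrability and without finite speed of propagation, infinite volume dynamics are known for the Gibbs measures of defocusing Schr\"odinger equations, by work of Bourgain \cite{B00} and, up to the quintic power, of Bringmann and Staffilani \cite{BS}. These measures live on continuous functions.
\end{itemize}
We know of no earlier construction of white noise dynamics on the line for a non-integrable dispersive equation.

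Apart from the idea taken from \cite{G}, the proof uses two known devices. The first is Bourgain's \cite{B94}, \cite{B00}: invariance bounds the approximations by $A\sim\sqrt{\log K}$ for all $|t|\le T$, and a Gronwall factor $\exp(o(A^2))$ is then beaten by errors that are powers of $K$. The second is the normal form method \cite{Sh}, \cite{BIT}. A single normal form would reproduce the divergent square of the noise. We therefore remove the nonresonant interactions one scale at a time, starting with the largest.

\subsection{On the Kawahara equation}

On the circle, \eqref{Kaw} is globally well-posed in $H^{-1}$ by a result of Kato \cite{Ka}, so the difficulty lies in the infinite volume.

\begin{theorem}\label{main2}
All assertions of Theorem \ref{main1} hold for \eqref{Kaw}, for every $\beta\in\R$.
\end{theorem}

This equation has no resonances with all three frequencies large, and we need \eqref{block} only for blocks near the origin. The new difficulty is the derivative in the nonlinearity. We use an implicit normal form, in the spirit of the paracontrolled ansatz \cite{GIP}, which leaves a transport term with a regular coefficient.

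The method has limits. It does not reach third order dispersion, so it gives no new proof of \cite{KMV}. It does not cover $d_1=d_2$ in \eqref{SHG}. And $u$ is unique as the limit in a); we do not claim that every process satisfying c) coincides with it.

\section{Estimates for the truncated flows}\label{truncated}

This section applies to both models. From now on $T$ is fixed, and constants may depend on $T$, $\vartheta$, and the equation. For periodic functions $\|\cdot\|_2$ is the $L^2$-norm over a period with respect to the normalized measure, so that $\|f\|_2\le\|f\|_\infty$. The letters $K,L,M,N$ denote dyadic numbers. An interval of length $2N$ meets at most four blocks of a larger scale, hence
\begin{equation}\label{mono}
|f|_N\le C|f|_{M}\qquad\text{for all }N\le M .
\end{equation}

\begin{lemma}\label{static}
The solution $w=u^{L,K}$ is global, and $w(t)$ has the law of $P_Ku_0^L$ for each $t$. With probability at least $1-(KL)^{-1}$ we have, with $A=C\sqrt{\log(KL)}$,
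\begin{equation}\label{good}
|w(t)|_N\le AN^{1/2}\qquad\text{for all }|t|\le T,\ N\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $v(0)$ be the part of $u_0^L$ with frequencies $|\xi|<2K$, and let $v$ solve
\begin{equation}\label{ode}
\LL v=P_KQ(P_Kv,P_Kv).
\end{equation}
Then $w=P_Kv$. The system \eqref{ode} is Hamiltonian, in the case of \eqref{Kaw} after fixing the conserved mean, and it conserves the mass. So it is globally solvable and preserves both the Lebesgue measure and the Gaussian law of $v(0)$.

Consequently, for fixed $t,x,n,N$ the variable $\psi(D/N-n)w(t,x)$ is centered Gaussian with variance $\ls N$. Only $N\le4K$ and $|n|\ls K$ have to be considered, since $|w|_N\ls\|w\|_\infty\ls|w|_K$. By Markov's inequality the mass is $\ls(KL)^2$ outside an event of probability $\frac12(KL)^{-1}$. Then the $t$- and $x$-derivatives of these variables are bounded by a power of $KL$. It thus suffices to check \eqref{good} on a grid of $(KL)^C$ points, and the Gaussian tail bound concludes the proof.
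\end{proof}

In particular, \eqref{good} implies $\|P_Nw\|_\infty\ls AN^{1/2}$ and $\|w\|_\infty\ls AK^{1/2}$. When the period is much larger than the cutoff, a crude argument allows us to double it.

\begin{lemma}\label{period}
Let $L\ge K^{24}$ be large. Outside an event of probability $\ls L^{-1}$,
$$\sup_{|t|\le T}\|u^{L,K}(t)-u^{2L,K}(t)\|_{\XX}\ls L^{-1/5}.$$
\end{lemma}

\begin{proof}
Let $z$ be the difference and $\rho(x)=e^{-|x|^{1/2}}$. The variance of $z(0,x)$ is always $\ls K$. For $|x|\le L/4$ it is $\ls Ke^{-cL^{2/3}}$, because the two periodized noises agree on $(-\frac L2,\frac L2)$. Hence $\E\|\rho z(0)\|_{L^2(\R)}^2\ls e^{-\sqrt L/2}$. We may therefore assume that $\|\rho z(0)\|_{L^2(\R)}\le e^{-\sqrt L/8}$, and that \eqref{good} holds for both solutions.

In \eqref{trunc} we can replace $\omega(D)$ by $\omega(D)P_{2K}$. This operator, $P_K^2$, and $\pd_xP_K^2$ are convolutions with kernels $k$ satisfying $\int|k|\rho^{-1}dx\ls K^5$. Since $\rho(x)\le\rho(y)/\rho(x-y)$, Young's inequality gives
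$$\|\rho\,\pd_tz\|_{L^2(\R)}\ls AK^{11/2}\|\rho z\|_{L^2(\R)}\ls L^{1/4}\|\rho z\|_{L^2(\R)}.$$
So $\|\rho z(t)\|_{L^2(\R)}\le e^{-\sqrt L/10}$ for $|t|\le T$. We use this for $|x|\le\sqrt L$, and $|z|\ls AK^{1/2}$ for $|x|>\sqrt L$. The result is $\|\lb x\rb^{-1}z(t)\|_{L^2(\R)}\ls L^{-1/5}$, and $J^{-6}$ is bounded on this weighted space.
\end{proof}

The main step is to double the cutoff. It is based on the following deterministic statement, which is proved in Section \ref{schr} for \eqref{NLS} and in Section \ref{kawa} for \eqref{Kaw}.

\begin{prop}\label{key}
Let $K$ be large and $L\le K^{25}$. Assume that $w=u^{L,K}$ and $w'=u^{L,2K}$ satisfy \eqref{good} with $A=C\sqrt{\log K}$. Then for $|t|\le T$:
\begin{itemize}
\item[a)] $\|J^{-6}(w-w')\|_2\le K^{-1/9}$.
\item[b)] If $\log K\le N\le K^{1/16}$, then $\LL w-Q(P_Nw,P_Nw)=\LL g+h$ with
$$\|J^{-6}g\|_\infty+\|J^{-6}\omega(D)g\|_\infty+\|J^{-6}h\|_\infty\ls A^3N^{-1/2}.$$
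The same holds for $w'$.
\end{itemize}
\end{prop}

\section{Block estimates for the Schr\"odinger systems}\label{schr}

\subsection{Bilinear estimates}

Preparations: Differences will be measured in the norms
$$\|f\|_{(N)}=\|(N+|D|)^{-3/4}f\|_2 .$$
Writing $f_n=\psi(D/N-n)f$, we have
\begin{equation}\label{sq}
\|f\|_{(N)}^2\sim N^{-3/2}\sum_n\lb n\rb^{-3/2}\|f_n\|_2^2 .
\end{equation}
For $N_0\le N$ it follows that
\begin{equation}\label{compare}
\|f\|_{(N)}\le\|f\|_{(N_0)}\le(N/N_0)^{3/4}\|f\|_{(N)},\qquad \|f\|_{(N_0)}\ls|f|_N .
\end{equation}

For each product in $Q$ let $\Gamma=\{\Omega_0=0\}\subset\R^2$. This is the origin, or the union of at most two lines through it. Let $\tilde\kappa$ be the indicator function of $\{\operatorname{dist}(\cdot,\Gamma)\le2\e\}$, mollified with a radial bump supported in the ball of radius $\e$. Put
$$\kappa(\xi_1,\xi_2)=1-\big(1-\chi(\xi_1)\chi(\xi_2)\big)\big(1-\tilde\kappa(\xi_1,\xi_2)\big).$$
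Then $\kappa=1$ on $[-1,1]^2$ and within distance $\e$ of $\Gamma$, and $\kappa$ is supported within bounded distance of $\Gamma$. Since $\Gamma$ meets the line $\xi_1+\xi_2=0$ only at the origin, we can fix $\e\in(0,1)$ so small that
\begin{equation}\label{lowout}
\kappa(\xi_1,\xi_2)=\chi(\xi_1)\chi(\xi_2)\qquad\text{if }|\xi_1+\xi_2|\le\e .
\end{equation}
We define $Q^N$ and $B^N$ by inserting into each product in $Q$ the multipliers
$$\kappa(\xi/N)\qquad\text{and}\qquad\frac{\kappa(\xi/N)-\kappa(2\xi/N)}{i\Omega(\xi)},\qquad\xi=(\xi_1,\xi_2),$$
respectively. Both operators are symmetric, and
\begin{equation}\label{homol}
\LL B^N(v,v)=Q^N(v,v)-Q^{N/2}(v,v)+2B^N(v,\LL v).
\end{equation}

\begin{lemma}\label{bil}
Let $N$ be large, and let $R$ be one of $Q^N$, $Q^{N/2}$, $N^2B^N$. Then
$$|R(f,g)|_N\ls|f|_N|g|_N\qquad\text{and}\qquad\|R(f,g)\|_{(N)}\ls|f|_N\|g\|_{(N)} .$$
\end{lemma}

\begin{proof}
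It suffices to treat one product. Its multiplier $m$ is supported within distance $O(N)$ of $\Gamma$, and we claim that $|\pd^\alpha m|\ls_\alpha N^{-|\alpha|}$. This is clear for the first two operators. For the third, factor $\Omega_0=\ell_1\ell_2$ into complex linear forms. On the support of $m$ we have $|\ell_i|\gs\operatorname{dist}(\xi,\Gamma)\gs N$. This gives the claim for $\Omega_0$ in place of $\Omega$, and the additive constant is harmless for large $N$.

Hence $m$, smoothly localized to a square of side $O(N)$, has an inverse Fourier transform of $L^1(\R^2)$-norm $O(1)$. Therefore
$$\|R(f_n,g_{n'})\|_p\ls\|f_n\|_\infty\|g_{n'}\|_p,\qquad p\in\{2,\infty\}.$$
This term has its frequencies within $2N$ of $N(n+n')$, and it vanishes unless $(n,n')$ lies within bounded distance of $\Gamma$. By \eqref{nondeg}, none of $\xi_1$, $\xi_2$, $\xi_1+\xi_2$ vanishes on a line of $\Gamma$. So for the contributing pairs $\lb n'\rb\sim\lb n+n'\rb$, and each of the numbers $n'$ and $n+n'$ determines the pair up to $O(1)$ possibilities. The first estimate follows from the case $p=\infty$, the second from the case $p=2$ and \eqref{sq}.
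\end{proof}

\subsection{Removing the nonresonant interactions}

Let $N_0$ be the least dyadic number with
$$\theta:=AN_0^{-3/2}\le\e_0,$$
where $\e_0$ is a small constant. Then $N_0\sim A^{2/3}$. Let $\Pi$ be the identity or one of $P_K^2$, $P_{2K}^2$; all three are bounded in the norms above. Given $M\ge N_0$ and a trigonometric polynomial $v$, we put $v_M=v$, $E_M=0$, and define for $N=M,M/2,\dots,2N_0$
\begin{align*}
b_N&=\Pi B^N(v_N,v_N),\qquad v_{N/2}=v_N-b_N,\\
E_{N/2}&=E_N+\Pi Q^{N/2}(b_N,v_N+v_{N/2})-2\Pi B^N\big(v_N,\Pi Q^N(v_N,v_N)+E_N\big).
\end{align*}
From here on a dyadic subscript refers to this recursion. All these quantities are polynomial maps of $v$. If $v$ depends on time and $\LL v=\Pi Q^M(v,v)+f$, then \eqref{homol} and induction give
\begin{equation}\label{reduced}
\LL v_N=\Pi Q^N(v_N,v_N)+E_N+Dv_N[f],
\end{equation}
where $Dv_N$ is the derivative of the map $v\mapsto v_N$.

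\begin{lemma}\label{descent}
Assume $|v|_N\le2AN^{1/2}$ for $N_0\le N\le M$. Then for these $N$
\begin{equation}\label{size}
|v_N-v|_N\ls A^2N^{-1},\qquad|E_N|_N\ls A^3N^{-1/2}.
\end{equation}
Moreover, if a dot denotes the derivative in a direction $\dot v$,
\begin{equation}\label{lip}
\|\dot v_N-\dot v\|_{(N_0)}\le\tfrac12\|\dot v\|_{(N_0)},\qquad\|\dot E_N\|_{(N_0)}\ls A^2N_0^{-1}\|\dot v\|_{(N_0)}.
\end{equation}
\end{lemma}

\begin{proof}
We argue by downward induction. Suppose that $|v_{N'}|_{N'}\le3A{N'}^{1/2}$ and $|E_{N'}|_{N'}\le A^2N'$ for all $N'>N$. Lemma \ref{bil} gives for these $N'$
$$|b_{N'}|_{N'}\ls A^2{N'}^{-1},\qquad|E_{N'/2}-E_{N'}|_{N'}\ls A^3{N'}^{-1/2}.$$
Summing with the help of \eqref{mono}, we obtain \eqref{size} at the scale $N$. Since $AN^{-3/2}\le\e_0$, this reproduces the induction hypothesis, if $\e_0$ is small.

Next we differentiate the recursion. In each resulting term we apply the second estimate of Lemma \ref{bil}, with the dotted factor in the role of $g$. This yields
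\begin{align*}
\|\dot b_N\|_{(N)}&\ls AN^{-3/2}\|\dot v_N\|_{(N)},\\
\|\dot E_{N/2}-\dot E_N\|_{(N)}&\ls A^2N^{-1}\|\dot v_N\|_{(N)}+AN^{-3/2}\|\dot E_N\|_{(N)}.
\end{align*}
With $\lambda=N/N_0$, \eqref{compare} turns these into
\begin{align*}
\|\dot b_N\|_{(N_0)}&\ls\theta\lambda^{-3/4}\|\dot v_N\|_{(N_0)},\\
\|\dot E_{N/2}-\dot E_N\|_{(N_0)}&\ls A^2N_0^{-1}\lambda^{-1/4}\|\dot v_N\|_{(N_0)}+\theta\lambda^{-3/4}\|\dot E_N\|_{(N_0)}.
\end{align*}
The powers of $\lambda$ are summable and $\theta$ is small, so \eqref{lip} follows.
\end{proof}

\subsection{Proof of Proposition \ref{key} for the system \eqref{NLS}}

We apply the recursion to $w$ with $M=4K$ and $\Pi=P_K^2$, and to $w'$ with $M=4K$ and $\Pi=P_{2K}^2$. On these functions $Q^M=Q$, so \eqref{reduced} holds with $f=0$.

\medskip

Part b). For large $K$ we have $N\ge\log K\ge N_0$. We take $g=w-w_N$ and $h=h_1+h_2$, where
\begin{align*}
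h_1&=E_N+\Pi\big(Q^N(w_N,w_N)-Q^N(w,w)\big),\\
h_2&=\Pi Q^N(w,w)-Q(P_Nw,P_Nw).
\end{align*}
By Lemmas \ref{bil} and \ref{descent}, $|g|_N+|h_1|_N\ls A^3N^{-1/2}$ and $|h_2|_N\ls A^2N$. Summation over the blocks shows that $J^{-6}$ and $J^{-6}\omega(D)$ are bounded from $|\cdot|_N$ to $L^\infty$. By \eqref{lowout} the frequencies of $h_2$ satisfy $|\xi|\ge\e N$, so that $\|J^{-6}h_2\|_\infty\ls N^{-6}|h_2|_N$. This proves b) for $w$, and likewise for $w'$.

\medskip

Part a). We stop the recursion at a scale $N_1\sim K^{1/4}$ and put $v=w_{N_1}$. By \eqref{size}, \eqref{mono}, and \eqref{compare},
\begin{equation}\label{start}
\|v-w\|_{(N_0)}\ls A^2N_1^{-1},\qquad|v|_N\le2AN^{1/2}\quad\text{for }N_0\le N\le N_1 .
\end{equation}
Furthermore
$$\LL v=Q^{N_1}(v,v)+f,\qquad f=E_{N_1}+(\Pi-1)Q^{N_1}(v,v).$$
The last term has $|\cdot|_{N_1}$-norm $\ls A^2N_1$, and its frequencies satisfy $|\xi|\ge K$. Summing the squares of its blocks, we get
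$$\|f\|_{(N_0)}\ls A^3N_1^{-1/2}+A^2N_1^{1/2}K^{-1/4}\ls A^3K^{-1/8}.$$
The same holds for $v'=w'_{N_1}$, with a forcing term $f'$. Thus $v$ and $v'$ solve one and the same equation up to small errors.

Now we restart the recursion, with $M=N_1$ and $\Pi=1$. Let
$$\mathcal N(v)=v_{N_0},\qquad F(v)=Q^{N_0}(v_{N_0},v_{N_0})+E_{N_0}.$$
The second condition in \eqref{start} defines a convex set. Integrating \eqref{lip} along the segment from $v$ to $v'$, and using Lemma \ref{bil} for $Q^{N_0}$, we find
\begin{align*}
\|\mathcal N(v)-\mathcal N(v')\|_{(N_0)}&\sim\|v-v'\|_{(N_0)},\\
\|F(v)-F(v')\|_{(N_0)}&\ls AN_0^{1/2}\|v-v'\|_{(N_0)}.
\end{align*}
By \eqref{reduced} and \eqref{lip},
$$\|\LL\mathcal N(v)-F(v)\|_{(N_0)}\le\tfrac32\|f\|_{(N_0)},$$
and the same is true for $v'$. The linear flow is isometric in $\|\cdot\|_{(N_0)}$. The function $w(0)-w'(0)$ has frequencies $|\xi|\ge K$, so its norm is $\ls AK^{-1/4}$. Gronwall's inequality and \eqref{start} now give
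$$\|w(t)-w'(t)\|_{(N_0)}\ls A^3K^{-1/8}\exp(CAN_0^{1/2}).$$
Here $AN_0^{1/2}\sim A^{4/3}\sim(\log K)^{2/3}$, so the right hand side is $K^{-1/8+o(1)}$. Since $\|J^{-6}z\|_2\ls N_0^{3/4}\|z\|_{(N_0)}$, part a) follows. \qed

\section{Estimates for the Kawahara equation}\label{kawa}

Preparations: In this section $N_0\sim A^{2/7}$ is the least dyadic number with $AN_0^{-7/2}\le\e_0$. We fix $N$ with $N_0\le N\le K^{1/16}$ and replace $w$ by $N^{-4}w(N^{-5}t,x/N)$, without changing its name. This turns $\beta$ into $\beta N^{-2}$, so we may assume $|\beta|\le1$. The time interval becomes $|t|\le N^5T$.

Let $\Delta_1=P_1$ and $\Delta_M=P_M-P_{M/2}$ for $M\ge2$. We use the norms
$$\|f\|_{C^s}=\sup_MM^s\|\Delta_Mf\|_\infty,\qquad\|f\|_{H^s}^2=\sum_MM^{2s}\|\Delta_Mf\|_2^2 .$$
All constants below are independent of the period. With $\theta=AN^{-7/2}\le\e_0$, the bound \eqref{good} gives $\|w\|_{C^{-1/2}}\ls\theta$. We write the equation as $\LL w=\pd_x(w^2)+f$. The truncation error $f$ has frequencies $|\xi|\sim K/N$, and $\|w\|_\infty\ls\theta(K/N)^{1/2}$. Hence
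\begin{equation}\label{force}
\|f\|_{C^{-9/4}}+\|f\|_{H^{-9/4}}\ls\theta^2(K/N)^{-1/4}.
\end{equation}
The same applies to $w'$.

The resonance function is
$$\Omega=(\xi_1+\xi_2)\xi_1\xi_2\Sigma,\qquad\Sigma=5(\xi_1^2+\xi_1\xi_2+\xi_2^2)-3\beta .$$
We now define $\kappa$ by
$$1-\kappa=\big(1-\chi(4\xi_1)\big)\big(1-\chi(4\xi_2)\big)\big(1-\chi(\xi_1)\chi(\xi_2)\big).$$
Then \eqref{lowout} holds with $\e=\frac14$. Let $Q^\kappa$ be $Q$ with the multiplier $\kappa$ inserted, that is
\begin{equation}\label{Qk}
Q^\kappa(y,y)=\pd_x\big(2yP_{1/4}y-(P_{1/4}y)^2+(P_1y-P_{1/4}y)^2\big).
\end{equation}
Let $B$ be the bilinear operator with the real, even multiplier $(1-\kappa)/(\xi_1\xi_2\Sigma)$. For smooth $y$,
\begin{equation}\label{homol2}
\LL B(y,y)=\pd_x(y^2)-Q^\kappa(y,y)+2B(y,\LL y).
\end{equation}

\begin{lemma}\label{Kbil}
\hfill
\begin{itemize}
\item[a)] Let $X\in\{C,H\}$ and $\frac12<s<\frac72$, or $X=C$ and $s=\frac12$. Then
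$$\|B(f,g)\|_{X^{3-s}}\ls\|f\|_{C^{-1/2}}\|g\|_{X^{-s}}.$$
In addition, $\|B(f,g)\|_2\ls\|f\|_{C^{-3/2}}\|g\|_{H^{-9/4}}$.
\item[b)] For real valued $c$ and $z$,
$$|\lb\pd_x(cz),z\rb_{H^{-9/4}}|\ls\|c\|_{C^{5/2}}\|z\|_{H^{-9/4}}^2 .$$
\end{itemize}
\end{lemma}

\begin{proof}
On the support of $1-\kappa$ we have $|\xi_1|,|\xi_2|\ge\frac14$ and $\max|\xi_i|\ge1$, hence $\Sigma\ge\frac34\max|\xi_i|^2$. On a dyadic rectangle each $\xi_i$-derivative of the multiplier gains a factor $M_i^{-1}$. So for $p\in\{2,\infty\}$
$$\|B(\Delta_{M_1}f,\Delta_{M_2}g)\|_p\ls\min(M_1,M_2)^{-1}\max(M_1,M_2)^{-3}\|\Delta_{M_1}f\|_\infty\|\Delta_{M_2}g\|_p .$$
For the first estimate in a) we normalize $f$ and $g$ and distinguish three cases.

\medskip

Case 1: $M_1\ll M_2$. The output has frequency $\sim M_2$, and the sum over $M_1$ is $\ls M_2^{-3}\|\Delta_{M_2}g\|_p$.

Case 2: $M_2\ll M_1$. The output has frequency $\sim M_1$, and the sum over $M_2$ is $\ls M_1^{-5/2}\sum M_2^{s-1}$. This is $O(M_1^{s-3-\delta})$ for some $\delta>0$, if $s>\frac12$, and $O(M_1^{-5/2})$, if $s=\frac12$.

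Case 3: $M_1\sim M_2$. The contribution is $\ls M_1^{s-7/2}$. At output frequency $M$ we sum over $M_1\gs M$ and get $M^{s-7/2}$.

\medskip

Each of these bounds is sufficient. In the second estimate in a) every dyadic term is $\ls\max(M_1,M_2)^{-1/4}$, which is summable.

For b) we normalize $c$ and $z$, and in the term with index $M$ we split $c=c'+c''$ with $c'=P_{M/16}c$. We have
$$\|\Delta_M\pd_x(c''z)\|_2\ls M\sum_{M_1\gs M}M_1^{-5/2+9/4}\ls M^{3/4},$$
which is acceptable. Furthermore
$$\Delta_M\pd_x(c'z)=\pd_x(c'\Delta_Mz)+\pd_x[\Delta_M,c']z .$$
Paired with $\Delta_Mz$, the first term gives $\frac12\lb\pd_xc',(\Delta_Mz)^2\rb$. The second has $L^2$-norm $\ls\|\pd_xc\|_\infty\sum_{M'\sim M}\|\Delta_{M'}z\|_2$. Summation over $M$ gives b).
\end{proof}

We shall also use that multiplication is bounded as a map
\begin{equation}\label{prod}
\begin{gathered}
C^{-1/2}\times C^{5/2}\to C^{-1/2},\qquad C^{-1/2}\times H^{3/4}\to H^{-1},\\
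C^{5/2}\times H^{-9/4}\to H^{-9/4}.
\end{gathered}
\end{equation}
These are standard paraproduct estimates \cite[Chapter 2]{BCD}; in each of them the two indices have a positive sum.

By Lemma \ref{Kbil} and the contraction principle there is a unique real $y$ with
\begin{equation}\label{ansatz}
w=y+b,\qquad b=B(y,y),\qquad\|y\|_{C^{-1/2}}\ls\theta .
\end{equation}
We have $\|b\|_{C^{5/2}}\ls\theta^2$. By the implicit function theorem $y$ is $C^1$ in time. Since $w$ is smooth and $B$ gains derivatives, $y$ and $\pd_ty$ are smooth in $x$. Inserting \eqref{ansatz} into the equation and using \eqref{homol2}, we see that $\pd_x(y^2)$ cancels:
$$\LL y+2B(y,\LL y)=F(y)+f,\qquad F(y):=Q^\kappa(y,y)+\pd_x(2yb+b^2).$$
The operator $1+2B(y,\cdot)$ is inverted by a Neumann series on each of $C^{-3/2}$, $C^{-9/4}$, $H^{-9/4}$, and $H^{-13/4}$. Therefore
\begin{equation}\label{yeq}
\LL y=G(y)+\tilde f,\qquad G(y):=(1+2B(y,\cdot))^{-1}F(y),
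\end{equation}
where $\tilde f$ again satisfies \eqref{force}.

\begin{lemma}\label{field}
Let $y,y'$ be smooth and real valued, with $C^{-1/2}$-norms $\ls\theta$. Then $\|G(y)\|_{C^{-3/2}}\ls\theta^2$ and
$$|\lb G(y)-G(y'),y-y'\rb_{H^{-9/4}}|\ls\theta\|y-y'\|^2_{H^{-9/4}} .$$
\end{lemma}

\begin{proof}
The first bound follows from \eqref{Qk} and \eqref{prod}. For the second we differentiate in a direction $z$ with $\|z\|_{H^{-9/4}}=1$, and denote the derivative by a dot. Lemma \ref{Kbil} gives $\|\dot b\|_{H^{3/4}}\ls\theta$. Put $c=P_{1/4}y+b$, so that $\|c\|_{C^{5/2}}\ls\theta$. By \eqref{Qk},
$$\dot F=2\pd_x(cz)+2\pd_x\big(y(P_{1/4}z+\dot b)+b\dot b\big)+r,$$
where $r$ has bounded frequencies and $\|r\|_2\ls\theta$. So \eqref{prod} yields
$$\|\dot F-2\pd_x(cz)\|_{H^{-2}}\ls\theta,\qquad\|\dot F\|_{H^{-13/4}}\ls\theta .$$
Differentiating $G=F-2B(y,G)$, we obtain
$$\dot G=\dot F-2B(G,z)-2B(y,\dot G).$$
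Here $\|B(G,z)\|_2\ls\theta^2$. It follows first that $\|\dot G\|_{H^{-13/4}}\ls\theta$, and then that $\|B(y,\dot G)\|_{H^{-1/4}}\ls\theta^2$. Altogether $\|\dot G-2\pd_x(cz)\|_{H^{-9/4}}\ls\theta$. Now we apply part b) of Lemma \ref{Kbil} and integrate along the segment from $y'$ to $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for the equation \eqref{Kaw}]
For a) we choose $N=N_0$, and let $y'$ correspond to $w'$. By Lemma \ref{Kbil} the $H^{-9/4}$-norms of $y-y'$ and $w-w'$ are comparable. At time zero they are $\ls(K/N)^{-7/4}$. By \eqref{yeq}, \eqref{force}, Lemma \ref{field}, and Gronwall's inequality,
$$\|w(t)-w'(t)\|_{H^{-9/4}}\ls N^5(K/N)^{-1/4}\exp(C\theta N^5),\qquad|t|\le N^5T .$$
Here $\theta N^5=AN_0^{3/2}\sim A^{10/7}\sim(\log K)^{5/7}$, so the right hand side is $K^{-1/4+o(1)}$. Undoing the scaling costs a power of $N_0$, and a) follows.

For b) we use the given $N$ and write
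$$\LL w-Q(P_1w,P_1w)=\LL b+h_1+\tilde f+h_2$$
with
\begin{align*}
h_1&=-2B(y,G)+\pd_x(2yb+b^2)-Q^\kappa(b,w+y),\\
h_2&=Q^\kappa(w,w)-Q(P_1w,P_1w).
\end{align*}
The estimates above give $\|h_1\|_{C^{-3/2}}\ls\theta^3$ and $\|h_2\|_{C^{-3/2}}\ls\theta^2$. The frequencies of $h_2$ satisfy $|\xi|\ge\frac14$.

On returning to the original variables, $b$ is multiplied by $N^4$, the other terms by $N^9$, and all frequencies by $N$. We obtain $\|g\|_\infty\ls A^2N^{-3}$ and
$$\|J^{-6}h\|_\infty\ls A^3N^{-3/2}+A^2N^{9/4}K^{-1/4}+A^2N^{-4}.$$
Since $N\le K^{1/16}$, and since $J^{-6}$ and $J^{-6}\omega(D)$ are bounded on $L^\infty$, this implies b).
\end{proof}

\section{Passage to the limit - proof of Theorems \ref{main1} and \ref{main2}}

Proposition \ref{key} controls the difference only on average over a very long period. Translation invariance converts this into a local bound.

\begin{lemma}\label{cutoff}
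Let $K$ be large and $L\le K^{25}$. Outside an event of probability $\ls K^{-1/10}$,
$$\sup_{|t|\le T}\|u^{L,K}(t)-u^{L,2K}(t)\|_{\XX}\le K^{-1/200}.$$
\end{lemma}

\begin{proof}
Let $z=w-w'$ be the difference, and let $\mathcal G$ be the event that the assumption of Proposition \ref{key} holds. Its complement has probability $\ls K^{-1}$. The law of $u_0^L$ and the event $\mathcal G$ are invariant under translations, and the truncated flows commute with them. So $\E[\mathbf 1_{\mathcal G}|J^{-6}z(t,x)|^2]$ does not depend on $x$, and part a) of the proposition gives
\begin{equation}\label{local}
\E\big[\mathbf 1_{\mathcal G}\|z(t)\|_{\XX}^2\big]\ls K^{-2/9},\qquad|t|\le T .
\end{equation}

Next we choose $N\sim K^{1/50}$ and integrate the identity in part b) over time. On $\mathcal G$ we have $\|J^{-6}\omega(D)w\|_\infty\ls A$ and $\|J^{-6}Q(P_Nw,P_Nw)\|_\infty\ls A^2N$. Hence
$$\|w(t)-w(s)\|_{\XX}\ls A^3N^{-1/2}\qquad\text{for }|t-s|\le N^{-2},$$
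and the same for $w'$. It therefore suffices to know that $\|z(t)\|_{\XX}\le K^{-1/100}$ at $O(N^2)$ equally spaced times. By \eqref{local} and Chebyshev's inequality, this fails on $\mathcal G$ with probability $\ls K^{1/25+1/50-2/9}\le K^{-1/10}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Part a). Let $u^{(n)}=u^{L,K}$ with $K=2^n$ and $L=K^{24}$. To get from $u^{(n)}$ to $u^{(n+1)}$ we double the period $24$ times by Lemma \ref{period}, and then the cutoff once by Lemma \ref{cutoff}. The errors and the exceptional probabilities decay geometrically in $n$. By the Borel-Cantelli lemma, $u^{(n)}$ converges almost surely in $C([-T,T],\XX)$, for every $T$, to a limit $u$. Moreover, almost surely
\begin{equation}\label{rate}
\sup_{|t|\le T}\|u^{(n)}(t)-u(t)\|_{\XX}\ls2^{-n/200}\qquad\text{for all large }n,
\end{equation}
and for a given $n$ this bound fails with probability $\ls2^{-n/10}$.

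Now let $L$ and $K$ be large and otherwise arbitrary. If $L<K^{24}$, we halve $K$ until $K^{24}\le L$. Lemma \ref{cutoff} applies at each of these steps. Once $L\ge K^{24}$, we halve $L$ until $L=K^{24}$, using Lemma \ref{period}. We arrive at some $u^{(n)}$ with $2^n\gs\Lambda^{1/24}$. Summing the geometric series gives a) with $\gamma=\frac1{4800}$.

\medskip

Part b). Write $S_nu_0=u^{(n)}(0)=P_Ku_0^L$. Then $S_nu_0\to u_0$ in $\XX$ in probability, so $u(0)=u_0$. By Lemma \ref{static}, $u^{(n)}(t)$ has the law of $S_nu_0$. Hence $u(t)$ has the law $\mu$.

For the group property, we split $u_0$ into the finitely many Fourier coefficients that form $v(0)$ in \eqref{ode} and an independent remainder. Let $\Psi_t^n$ evolve the former by \eqref{ode} and leave the latter fixed. This is a group of transformations preserving $\mu$, and $u^{(n)}(t)=S_n\Psi_t^nu_0$. The variable $\|S_n\Psi_t^nu_0-\Psi^n_tu_0\|_{\XX}$ has the same law as $\|S_nu_0-u_0\|_{\XX}$. So $\Psi_t^n\to\Phi_t$ in probability.

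It follows that $\varphi\circ\Psi_t^n\to\varphi\circ\Phi_t$ in $L^2(\mu)$ for bounded continuous $\varphi$. All these composition operators are isometries, so the convergence extends to every $\varphi\in L^2(\mu)$. Strong convergence of isometries respects products, and we obtain $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost surely.

\medskip

Part c). Given a large $N$, we take $K=2^n=N^{3000}$ and $w=u^{(n)}$. Almost surely, the assumption of Proposition \ref{key} and \eqref{rate} hold for all large $N$. Let $\varphi\in C_c^\infty((-T,T)\times\R)$. Part b) of the proposition gives
$$|\lb\LL w-Q(P_Nw,P_Nw),\varphi\rb|\ls_\varphi(\log N)^{3/2}N^{-1/2}.$$
Since $\|\lb x\rb^{-1}P_Nf\|_{L^2(\R)}\ls N^6\|f\|_{\XX}$, we get from \eqref{rate}
$$|\lb Q(P_Nw,P_Nw)-Q(P_Nu,P_Nu),\varphi\rb|\ls_\varphi N^{12}N^{-15}\Big(1+\sup_{|t|\le T}\|u(t)\|_{\XX}\Big).$$
Finally $\lb\LL w,\varphi\rb\to\lb\LL u,\varphi\rb$. Letting $N\to\infty$ proves c).
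\end{proof}

\end{document}
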